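\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ol}{\overline}
\newcommand{\db}{\bar\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}\par\nopagebreak}

\begin{document}
\title[Dirichlet on the unit interval]{A nontrivial Dirichlet algebra whose\\ maximal ideal space is the unit interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that $[0,1]$ is the maximal ideal space of a nontrivial uniform algebra, and that the algebra can be taken to be normal, antisymmetric, and Dirichlet on $[0,1]$. This answers a 1957 question of Gelfand. A variant of the construction gives a polynomially convex arc in $\C^2$ on which the polynomials are not dense in the continuous functions. A separate construction gives a Dirichlet algebra with proper Shilov boundary and dense exponentials, and hence with no nontrivial Gleason parts. This answers a 1960 question of Wermer and a 2008 question of Dales and Feinstein.
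\end{abstract}

\maketitle

\section{Introduction}

Alexander Izzo \cite[Theorems~1.4 and~1.7]{Izzo} recently settled a problem of John Wermer by constructing a nontrivial uniform algebra that is Dirichlet on its maximal ideal space. That space has dimension~$1$ and trivial first \v Cech cohomology, but it is not locally connected. The main purpose of this paper is to show that the space can be taken to be $[0,1]$. It was not previously known whether $[0,1]$ is the maximal ideal space of any nontrivial uniform algebra. (Terminology is reviewed in Section~\ref{notation}.)

We will answer four questions.

\begin{question}[Gelfand \cite{Gelfand}]\label{Q1}
Is $C([0,1])$ the only uniform algebra whose maximal ideal space is $[0,1]$?
\end{question}

\begin{question}[see \cite{IS}]\label{Q2}
Does $P(J)=C(J)$ hold for every polynomially convex arc $J$ in $\C^n$?
\end{question}

\begin{question}[Wermer {\cite[p.~381~(b)]{W0}}]\label{Q3}
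Can a Dirichlet algebra with proper Shilov boundary have only one-point Gleason parts?
\end{question}

\begin{question}[Dales and Feinstein {\cite[Section~4]{DF}}]\label{Q4}
Can a uniform algebra with proper Shilov boundary have dense exponentials?
\end{question}

The first two have negative answers and the last two affirmative ones.

\begin{theorem}\label{main}
There exists a nontrivial uniform algebra with maximal ideal space $[0,1]$ that is normal, antisymmetric, and Dirichlet on $[0,1]$.
\end{theorem}

\begin{theorem}\label{arc}
There exists a polynomially convex arc $J$ in $\C^2$ such that $P(J)\neq C(J)$. Moreover, $P(J)$ is normal.
\end{theorem}

\begin{theorem}\label{hull}
There exists a uniform algebra $A$ on a compact metrizable space $X$ such that $A$ is Dirichlet on $X$, the set $\exp A$ is dense in $A$, and $X$ is a proper subset of the maximal ideal space of $A$. Every Gleason part for $A$ consists of a single point.
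\end{theorem}

From the interval one passes easily to other spaces.

\begin{theorem}\label{spaces}
{\rm(i)} Every compact space $X$ that contains an arc is the maximal ideal space of a nontrivial normal uniform algebra that is Dirichlet on $X$.

{\rm(ii)} Every compact manifold $X$ of positive dimension, with or without boundary, is the maximal ideal space of an essential uniform algebra that is Dirichlet on $X$.
\end{theorem}

In particular, a locally connected compact metrizable space is the maximal ideal space of a nontrivial uniform algebra if and only if it is infinite. Part~(i) also gives a negative answer to \cite[Question~1.9]{Izzo}, which concerns planar sets with empty interior and connected complement. Part~(ii) was proved in dimensions at least $3$, with strong regularity in addition, in \cite[Theorem~1.10]{Izzo}.

We next describe earlier work. Nontrivial uniform algebras \emph{defined} on $[0,1]$ have long been known, and Andrew Browder and Wermer \cite{BW} found Dirichlet ones, but in these examples the maximal ideal space is larger than the interval. The closest previous result on the interval appears to be that of Joel Feinstein and Izzo \cite{FI2}, who obtained an algebra that is logmodular and regular on $[0,1]$, again with larger maximal ideal space. They record as open whether a nontrivial algebra on $[0,1]$ can be normal, and whether it can be both Dirichlet and regular on $[0,1]$. Theorem~\ref{main} settles both points. It also shows that Brian Cole's counterexample to the peak point conjecture \cite{Cole} has an analogue on the interval.

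Two properties of Izzo's example cannot be carried over to $[0,1]$. A uniform algebra on $[0,1]$ is trivial if it is strongly regular, by a theorem of Donald Wilken \cite{Wilken}, or if it has dense exponentials, by a theorem of \v Cirka \cite[Theorem~13.15 and Lemma~13.16]{Stout}.

Question~\ref{Q2} has an affirmative answer for smooth arcs \cite{Stol} and for rectifiable arcs \cite{Alex}. By Lavrentiev's theorem it has an affirmative answer for all arcs in $\C$, so the dimension in Theorem~\ref{arc} is the least possible. As for Questions~\ref{Q3} and~\ref{Q4}, algebras with proper Shilov boundary were known that have only one-point parts \cite{Cole}, that have dense invertible group \cite{DF}, and that are logmodular with dense squares \cite[Theorem~1.8]{Izzo}. Theorem~\ref{hull} contains these three existence statements.

In one respect our results fall short of Izzo's. His algebra has two generators, whereas those in Theorems~\ref{main} and~\ref{hull} are constructed with countably many, and we do not claim that the algebra in Theorem~\ref{arc} is Dirichlet. We do not know whether the algebras in Theorems~\ref{main} and~\ref{hull} can be finitely generated.

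The proof of Theorem~\ref{main} rests on a simple observation. Cover a rectangle by two overlapping rectangles, and consider pairs of holomorphic functions, one on each, that agree to order $m$ at a single point of the overlap. Topologically the two rectangles are now joined at just one point. But for large $m$ a \emph{bounded} pair is, by Montel's theorem, nearly a single holomorphic function, so $\ol z$ is almost as hard to approximate as before. Repeating this turns the rectangle into an arc and $z$ into a Peano curve. (That space-filling curves must occur was pointed out by Thomas Dawson \cite[Section~4.3]{Dawson}.) To obtain the Dirichlet property we adjoin variables with nearly prescribed real part and with imaginary part ranging over a long interval.

Several ingredients come from earlier work. Averaging over the fibers of an extension goes back to Cole \cite{Cole}. Cutting off an imaginary part far out, while keeping a lower bound for the distance from $\ol z$ to the algebra, is an idea of Izzo \cite{Izzo}. Joseph Sommese \cite{Sommese} showed that an algebra need not decompose at a point separating its maximal ideal space. The use of rapidly decreasing perturbations of curves in the proof of Theorem~\ref{arc} is in the spirit of \cite{W1}. The proof of Theorem~\ref{hull} combines Izzo's truncated logarithms with a quantitative form of the Hartogs phenomenon. It was suggested by Kerner's theorem on envelopes of holomorphy of coverings \cite{Kerner}, and it uses a Gaussian kernel in the manner of Baouendi and Treves \cite{BT}.

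Section~\ref{notation} fixes terminology, and Section~\ref{lemmas} contains the lemmas behind the first two theorems. Theorems~\ref{main}--\ref{spaces} are then proved in turn in Sections~\ref{main-section}--\ref{spaces-section}.

\section{Terminology and Notation}\label{notation}

Compact spaces are assumed to be Hausdorff. Let $A$ be a uniform algebra on a compact space $X$. It is \emph{nontrivial} if $A\ne C(X)$, \emph{natural} if its maximal ideal space is $X$, and \emph{Dirichlet on $X$} if $\Re A$ is dense in $C_\R(X)$. It is \emph{normal} if for any disjoint closed sets $E_0,E_1\subset X$ some function in $A$ equals $0$ on $E_0$ and $1$ on $E_1$. It is \emph{antisymmetric} if its only real-valued members are constant, and \emph{essential} if for no proper closed set $E$ does it contain all continuous functions vanishing on $E$. For a compact set $X$ in $\C^n$ or in the countable product $\C^\omega$, we write $P(X)$ for the closure in $C(X)$ of the polynomials in the coordinates.

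We will use the following standard facts.
\begin{enumerate}
\item[(F1)] A normal uniform algebra is natural \cite[Theorem~27.3]{Stout}.
\item[(F2)] If $A$ is nontrivial, there is a closed set $K\subset X$ such that $A|K$ is a nontrivial antisymmetric uniform algebra on $K$ (Bishop's theorem, \cite[Theorem~12.1]{Stout}).
\item[(F3)] If $A$ is Dirichlet on a metrizable $X$, then each point of $X$ is a peak point, so $X$ is the Shilov boundary.
\item[(F4)] If the squares are dense in $A$, then every Gleason part is a single point \cite[Lemma~1.1]{Cole}.
\end{enumerate}

The remaining definitions are special to this paper. The \emph{real coordinates} on $\C^n$ are $\Re z_1,\Im z_1,\dots,\Re z_n,\Im z_n$. A \emph{box} is a product of $2n$ bounded open intervals in these coordinates. A \emph{chain} $\cC$ in $\C^n$ consists of
\begin{enumerate}
\item a partition $0=t_0<\dots<t_r=1$, with intervals $I_j=[t_{j-1},t_j]$;
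\item boxes $B_1,\dots,B_r$ in $\C^n$;
\item points $c_0,\dots,c_r$, the \emph{nodes}, such that $c_{j-1}$ and $c_j$ lie in $B_j$ and differ in every real coordinate;
\item multi-indices $m_1,\dots,m_{r-1}$, each with $n$ positive entries, the \emph{orders}.
\end{enumerate}
We regard $B_j$ as belonging to $I_j$, and $c_j$ and $m_j$ as belonging to $t_j$. For multi-indices, $\alpha<m$ means strict inequality in every entry.

Let $H(\cC)$ be the set of tuples $f=(f_1,\dots,f_r)$, with $f_j$ bounded and holomorphic on $B_j$, such that
\begin{equation}\label{match}
\partial^\alpha f_j(c_j)=\partial^\alpha f_{j+1}(c_j)\qquad(1\le j<r,\ \alpha<m_j).
\end{equation}
No other relation is imposed where boxes overlap. Let $S(\cC)$ be the set of those $f\in H(\cC)$ whose entries are polynomials. Both sets are algebras, by the Leibniz rule. Put
\[
\|f-\ol z_1\|_\cC=\max_j\,\sup_{B_j}|f_j-\ol z_1|,\qquad
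d(\cC)=\inf_{f\in H(\cC)}\|f-\ol z_1\|_\cC .
\]

We will modify chains in two ways.

\emph{Splitting.} Choose an index $j$, a real coordinate $x$, and numbers $s_1<s_2$ strictly between $x(c_{j-1})$ and $x(c_j)$. Of the two boxes $B_j\cap\{x<s_2\}$ and $B_j\cap\{x>s_1\}$, let $B'$ be the one containing $c_{j-1}$ and $B''$ the one containing $c_j$. Then
\begin{equation}\label{apart}
c_{j-1}\notin\ol{B''}\quad\text{and}\quad c_j\notin\ol{B'}.
\end{equation}
Bisect $I_j$, and assign $B'$ to its left half and $B''$ to its right half. To the midpoint assign a node $c\in B'\cap B''$, differing from $c_{j-1}$ and $c_j$ in every real coordinate, and an order $(m,\dots,m)$.

\emph{Thickening.} Suppose given $\delta>0$ and real numbers $u_1,\dots,u_r$ with $|u_j-u_{j+1}|<\delta$. For $M>0$ put
\[
R_j=\{h\in\C:|\Re h-u_j|<\delta,\ |\Im h|<M\}.
\]
Choose $h_0\in R_1$, $h_r\in R_r$, and $h_j\in R_j\cap R_{j+1}$ for $0<j<r$, with distinct real parts and distinct imaginary parts. Keep the partition, and form the chain in $\C^{n+1}$ with boxes $B_j\times R_j$, nodes $(c_j,h_j)$, and orders $(m_j,m)$, where $m$ is a positive integer.

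If $\cC'$ arises from $\cC$ by either operation, we regard $S(\cC)$ as a subalgebra of $S(\cC')$. For a splitting we use $f_j$ on both $B'$ and $B''$. For a thickening we regard $f_j$ as independent of the new variable.

\section{Lemmas}\label{lemmas}

\begin{lemma}\label{split}
Let $D<d(\cC)$. In any splitting of $\cC$, the integer $m$ can be chosen so that the new chain $\cC'$ satisfies $d(\cC')\ge D$.
\end{lemma}

\begin{proof}
Otherwise for each $m$ there is a tuple $f^m\in H(\cC')$ with $\|f^m-\ol z_1\|_{\cC'}<D$. The boxes and nodes do not depend on $m$, and the tuples are uniformly bounded. By Montel's theorem a subsequence converges, uniformly on compact subsets of each box, to a tuple $f$ whose entries are within $D$ of $\ol z_1$. The conditions at the old nodes pass to the limit. At the new node $c$, the entries of $f$ on $B'$ and $B''$ have the same Taylor series, so they coincide on the connected set $B'\cap B''$. Together they define a holomorphic function on $B_j=B'\cup B''$. We thus obtain an element of $H(\cC)$ within $D$ of $\ol z_1$, contrary to $D<d(\cC)$.
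\end{proof}

\begin{lemma}\label{thicken}
Let $D<d(\cC)$, and let $\delta,u_1,\dots,u_r$ be as in the definition of thickening. Then $M$, the points $h_j$, and $m$ can be chosen so that the thickened chain $\cC'$ satisfies $d(\cC')\ge D$.
\end{lemma}

\begin{proof}
Suppose not. Fix $M$ and the points $h_j$, and let $m\to\infty$. As in the preceding proof, we obtain holomorphic functions $f_j$ on $B_j\times R_j$ with $|f_j-\ol z_1|\le D$ such that, for $\alpha<m_j$, the functions $\partial_z^\alpha f_j(c_j,\cdot)$ and $\partial_z^\alpha f_{j+1}(c_j,\cdot)$ have the same Taylor series at $h_j$. These two functions therefore coincide on the rectangle $R_j\cap R_{j+1}$. Call the common function $\varphi_{j,\alpha}$. By the Cauchy estimates in the variable $z$, we have $|\varphi_{j,\alpha}|\le C$ with $C$ independent of $M$.

Define
\[
F_j^M(z)=\frac1{2M}\int_{-M}^Mf_j(z,u_j+iy)\,dy\qquad(z\in B_j).
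\]
This function is holomorphic, and $|F_j^M-\ol z_1|\le D$. Since $|u_j-u_{j+1}|<\delta$, the rectangle $R_j\cap R_{j+1}$ contains the two segments $u_j+i(-M,M)$ and $u_{j+1}+i(-M,M)$. By Cauchy's theorem, the integrals of $\varphi_{j,\alpha}$ over these segments differ by at most $2C\delta$. Hence
\[
|\partial^\alpha F_j^M(c_j)-\partial^\alpha F_{j+1}^M(c_j)|\le C\delta/M\qquad(\alpha<m_j).
\]
Now let $M\to\infty$ and apply Montel's theorem once more. The limit satisfies \eqref{match} and is within $D$ of $\ol z_1$, again contrary to $D<d(\cC)$.
\end{proof}

\begin{lemma}\label{shrink}
Let $d(\cC)>1/2$ and $\vep>0$. Finitely many splittings transform $\cC$ into a chain whose boxes and intervals all have diameter less than $\vep$, with $d>1/2$ at every stage.
\end{lemma}

\begin{proof}
Lemma~\ref{split} lets us keep $d>1/2$, and each splitting halves an interval. So it is enough to show that, given a box $B$ with nodes $a,b$ and a real coordinate $x$, we can split $B$ into two or four boxes whose widths in the direction $x$ are at most $2/3$ that of $B$.

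Choose $s$ in the open middle third of the interval $x(B)$, different from $x(a)$ and $x(b)$. If $s$ lies between $x(a)$ and $x(b)$, split in the coordinate $x$, with $s_1,s_2$ close to $s$. If not, first split in some other real coordinate, choosing the new node $c$ so that $s$ separates $x(c)$ from $x(a)$ and $x(b)$. The first case then applies to each of the two new boxes.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{main-section}

\step{Step 1: We construct a sequence of chains.}

Let $\cC_0$ be the chain in $\C$ with the single box $\{|\Re z|<1,\ |\Im z|<1\}$ and the nodes $0$ and $(1+i)/2$. For $f$ holomorphic on this box and $0<\rho<1$,
\[
\Bigl|\int_{|z|=\rho}(\ol z-f)\,dz\Bigr|=2\pi\rho^2 .
\]
Hence $d(\cC_0)\ge1$.

Fix a dense sequence $(v_k)_{k\ge1}$ in $C_\R([0,1])$. Starting from $\cC_0$, we carry out rounds $k=1,2,\dots$. Round $k$ begins with a chain in $\C^k$ having $d>1/2$. By Lemma~\ref{shrink}, split until all boxes and intervals have diameter less than $1/k$ and the oscillation of $v_k$ on each interval is less than $1/k$. Then thicken, with $\delta=1/k$ and $u_j=v_k(t_j)$, using Lemma~\ref{thicken} to keep $d>1/2$. Below, ``chain'' means one of the chains arising in this process.

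\step{Step 2: We define the algebra.}

Let $T$ be the set of all partition points of the chains. It is dense in $[0,1]$. The node belonging to a point $t\in T$ is never moved; it only acquires further coordinates. It thus determines a sequence $(\gamma_1(t),\gamma_2(t),\dots)$ of complex numbers.

Consider a chain in $\C^n$. Every later box that belongs to a subinterval of $I_j$ projects into $B_j$, so $(\gamma_1,\dots,\gamma_n)$ maps $T\cap I_j$ into $B_j$. Since there are chains with arbitrarily small boxes, and consecutive boxes intersect, each $\gamma_i$ is uniformly continuous on $T$. Extend it continuously to $[0,1]$. Then
\begin{equation}\label{inside}
(\gamma_1,\dots,\gamma_n)(I_j)\subset\ol{B_j}.
\end{equation}

For $f\in S(\cC)$ define
\[
\widetilde f(t)=f_j(\gamma_1(t),\dots,\gamma_n(t))\qquad(t\in I_j).
\]
By \eqref{match} with $\alpha=0$, this is a well-defined continuous function on $[0,1]$. It is unchanged when $f$ is regarded as an element of $S(\cC')$ for a later chain $\cC'$. The functions $\widetilde f$ therefore form an algebra containing the constants. Let $A$ be its uniform closure.

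\step{Step 3: We prove that $A\ne C([0,1])$.}

Suppose that $\|\widetilde f-\ol\gamma_1\|<1/2$ for some $f\in S(\cC)$. Each box of a later chain $\cC'$ contains a node, and at that node the corresponding entry of $f$ differs from $\ol z_1$ by at most $\|\widetilde f-\ol\gamma_1\|$. The entries of $f$ come from a fixed finite set of polynomials, which are uniformly continuous on bounded sets. Hence $\|f-\ol z_1\|_{\cC'}<1/2$ once the boxes of $\cC'$ are small enough. This contradicts $d(\cC')>1/2$. So $\ol\gamma_1$ is at distance at least $1/2$ from $A$.

\step{Step 4: We prove that $A$ is normal and natural.}

Let $E_0,E_1$ be disjoint closed subsets of $[0,1]$. Choose a chain so fine that an interval meeting $E_0$ is neither equal nor adjacent to an interval meeting $E_1$. Put $e_j=1$ if $t_j$ is an endpoint of an interval meeting $E_1$, and $e_j=0$ otherwise.

If $e_{j-1}=e_j$, let $f_j$ be this constant. Otherwise let $f_j$ be a polynomial in $z_1$ that agrees with the constant $e_{j-1}$ at $c_{j-1}$, and with the constant $e_j$ at $c_j$, to an order exceeding all entries of the orders of the chain. Such a polynomial exists by Hermite interpolation, because the two nodes have different first coordinates. Then $f\in S(\cC)$, and $\widetilde f$ equals $0$ on $E_0$ and $1$ on $E_1$.

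Thus $A$ separates points and is a normal uniform algebra. By (F1), its maximal ideal space is $[0,1]$.

\step{Step 5: We prove that $A$ is Dirichlet on $[0,1]$.}

Let $\cC$ be the chain at the end of round $k$. The tuple all of whose entries are $z_{k+1}$ lies in $S(\cC)$, so $\gamma_{k+1}\in A$. By \eqref{inside}, we have $|\Re\gamma_{k+1}-v_k(t_j)|\le1/k$ on $I_j$. Hence $\|\Re\gamma_{k+1}-v_k\|\le2/k$. Every tail of the sequence $(v_k)$ is dense in $C_\R([0,1])$, so $\Re A$ is dense.

\step{Step 6: We arrange antisymmetry.}

Let $K$ be as in (F2). The algebra $A|K$ is normal and is Dirichlet on $K$, since both properties pass to restrictions. If $K$ were disconnected, normality would provide a nonconstant idempotent, contrary to antisymmetry. As $A|K$ is nontrivial, $K$ is a nondegenerate interval. Identifying $K$ with $[0,1]$ and applying (F1) completes the proof. \qed

\section{Proof of Theorem~\ref{arc}}\label{arc-section}

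\step{Step 1: We reduce the theorem to a statement about generators.}

Repeat the construction of Section~\ref{main-section} with all thickenings omitted. This gives chains $\cC_0,\cC_1,\dots$ in $\C$, each obtained from its predecessor by one splitting. Steps~2--4 of that section apply unchanged. They yield a nontrivial normal uniform algebra $A$ on $[0,1]$ and a function $\gamma=\gamma_1\in A$.

We will find $w\in A$ such that $\gamma$ and $w$ generate $A$. The map $(\gamma,w)$ is then injective, its image $J$ is an arc, and $P(J)$ is isomorphic to $A$. Since $A$ is natural, $J$ is polynomially convex, and the theorem follows.

Let $\cC$ be a chain in $\C$. Call $w\in S(\cC)$ \emph{separating} if, for $i<j$, the polynomial $w_i-w_j$ has no zero in $\ol{B_i}\cap\ol{B_j}$, except that when $j=i+1$ it has a zero of order exactly $m_i$ at $c_i$.

\step{Step 2: We prove that if $w$ is separating for $\cC$, and $\cC'$ is a splitting of $\cC$, then there are separating elements of $S(\cC')$ arbitrarily close to $w$.}

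Use the notation from the definition of splitting, and put $m_r=0$. Let $q$ be the tuple that equals $(z-c)^m(z-c_j)^{m_j}$ on $B''$ and $0$ on all other boxes of $\cC'$. Then $q\in S(\cC')$. We check that $w+\vep q$ is separating for all small $\vep>0$. Pairs of boxes not involving $B'$ or $B''$ are unaffected.

For the pair $B',B''$ the difference is $\vep q$. By \eqref{apart}, its only zero in $\ol{B'}\cap\ol{B''}$ is at $c$, and this zero has order $m$.

For a pair $B',B_i$ the difference is $w_j-w_i$. It has the required zeros, since $c_j\notin\ol{B'}$.

For a pair $B'',B_i$ with $i\ne j+1$, the polynomial $w_j-w_i$ has no zero in $\ol{B''}\cap\ol{B_i}$, since $c_{j-1}\notin\ol{B''}$. This persists when $\vep q$ is added, for small $\vep$.

For the pair $B'',B_{j+1}$ the same argument applies after division by $(z-c_j)^{m_j}$.

\step{Step 3: We prove that if $w$ is separating for $\cC$ and $f\in S(\cC)$, then $\widetilde f$ is a uniform limit of polynomials in $\gamma$ and $\widetilde w$.}

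Use coordinates $(z,\zeta)$ on $\C^2$. Let $Y$ be the union of the graphs $\{\zeta=w_j(z),\ z\in\ol{B_j}\}$. We first show that $Y$ is polynomially convex.

Let $W_1,\dots,W_s$ be the distinct polynomials among the $w_j$. The hull $\widehat Y$ lies in the union of the curves $\{\zeta=W_l(z)\}$. Let $p\notin Y$ lie on exactly one of these curves, say the first. The closed boxes $\ol{B_j}$ with $w_j=W_1$ are pairwise disjoint, because $w$ is separating, and none contains $z(p)$. By Runge's theorem, some polynomial $g$ has $g(z(p))=1$ and $|g|\le1/2$ on these boxes. The polynomials $g(z)^N\prod_{l\ge2}(\zeta-W_l(z))$ have a fixed nonzero value at $p$ and tend uniformly to $0$ on $Y$. So $p\notin\widehat Y$. It follows that $\widehat Y\setminus Y$ is finite. By the Shilov idempotent theorem, an isolated point of $\widehat Y$ lies in $Y$. Hence $\widehat Y=Y$.

Now enlarge each $B_j$ slightly, to a box containing $\ol{B_j}$, so that $w$ remains separating. The union $V$ of the graphs over the enlarged open boxes is a closed analytic subset of a neighborhood of $Y$. Two of the graphs meet only if they are consecutive, and then only over the corresponding node. Thus $f$ defines a function on $V$, equal to $f_j(z)$ on the $j$th graph. Near the point over $c_j$ where two graphs meet, this function is the restriction of
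\[
f_j(z)+(\zeta-w_j(z))\,\frac{f_{j+1}(z)-f_j(z)}{w_{j+1}(z)-w_j(z)},
\]
which is holomorphic by \eqref{match}. So $f$ is holomorphic on $V$.

Being polynomially convex, $Y$ has arbitrarily small Stein neighborhoods. By Cartan's Theorem~B, $f$ extends holomorphically to one of them. By the Oka--Weil theorem, $f$ is a uniform limit of polynomials on $Y$. Since $(\gamma,\widetilde w)$ maps $I_j$ into the $j$th graph, by \eqref{inside}, the assertion follows.

\step{Step 4: We construct the second generator.}

The algebras $S(\cC_k)$ increase and $A$ is separable. So we can choose $f^k\in S(\cC_k)$ such that every tail of $(\widetilde{f^k})$ is dense in $A$.

The element $w^0=0$ is separating for $\cC_0$. By Steps~2 and~3, we can choose inductively separating elements $w^k\in S(\cC_k)$ and polynomials $p_k$ such that
\[
\|\widetilde{w^k}-\widetilde{w^{k-1}}\|<2^{-k}
\quad\text{and}\quad
\|p_l(\gamma,\widetilde{w^k})-\widetilde{f^l}\|<1/l\quad(1\le l\le k).
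\]
Indeed, the inequalities with $l<k$ are preserved if $w^k$ is close enough to $w^{k-1}$, and $p_k$ is chosen afterwards. The limit $w\in A$ of the functions $\widetilde{w^k}$ satisfies $\|p_l(\gamma,w)-\widetilde{f^l}\|\le1/l$ for all $l$. Hence $\gamma$ and $w$ generate $A$. \qed

\section{Proof of Theorem~\ref{hull}}\label{hull-section}

We will construct an algebra in which $z_1$ and $z_2$ have no common zero on $X$ but generate a proper ideal.

In this section $U$ denotes a bounded open set in some $\C^n$, $n\ge2$, on which $1<|z_1|^2+|z_2|^2<4$. For a pair $g=(g_1,g_2)$ of smooth functions on $U$, write $z\cdot g=z_1g_1+z_2g_2$. Let $\|g\|$ be the larger of the supremum norms of $g_1$ and $g_2$, and let $\|\db g\|=\max_k\|\partial g/\partial\ol z_k\|$. We call $g$ a \emph{solution} if $z\cdot g=1$. One solution is
\[
b=(\ol z_1,\ol z_2)/(|z_1|^2+|z_2|^2).
\]
A \emph{$(t,N)$-solution} is a solution with $\|g\|\le e^t$ and $\|\db g\|\le e^{-Nt}$. We say that $U$ is \emph{obstructed} if there is an $N\ge1$ such that, for arbitrarily large $t$, no $(t,N)$-solution exists on $U$. An obstructed set is nonempty and carries no bounded holomorphic solution.

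\step{Step 1: We prove that the shell $U_0=\{z\in\C^2:1<|z|<2\}$ is obstructed.}

Given a solution $g$, put $s=b_1g_2-b_2g_1$. Then $g_1=b_1-z_2s$ and $g_2=b_2+z_1s$, so
\[
b_1\db g_2-b_2\db g_1=|z|^{-4}(\ol z_1\,d\ol z_2-\ol z_2\,d\ol z_1)+\db s .
\]
Take the wedge product with $dz_1\wedge dz_2$ and integrate over the sphere $|z|=3/2$. By Stokes' theorem, the last term contributes $0$, and the first term on the right contributes a nonzero multiple of the volume of the ball. Hence $\|\db g\|$ has a positive lower bound independent of $g$.

\step{Step 2: We prove that if $U$ is obstructed, $u$ is a real polynomial in the real coordinates, and $\eta>0$, then
\[
U'=\{(p,\zeta)\in U\times(\C\setminus\{0\}):\bigl|\log|\zeta|-u(p)\bigr|<\eta\}
\]
is obstructed.}

If $g$ is a solution on $U'$, then
\[
G(p)=\frac1{2\pi}\int_0^{2\pi}g(p,e^{u(p)+i\theta})\,d\theta
\]
is a solution on $U$, and $\|G\|\le\|g\|$. The derivative $\partial G/\partial\ol z_k$ is the mean over $\theta$ of
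\[
g_{\ol z_k}+(\zeta g_\zeta+\ol\zeta g_{\ol\zeta})\,u_{\ol z_k}.
\]
The $\theta$-derivative of the integrand defining $G$ is $i(\zeta g_\zeta-\ol\zeta g_{\ol\zeta})$, and it has mean zero. So $\zeta g_\zeta$ may be replaced by $\ol\zeta g_{\ol\zeta}$ in the last display. Thus $\|\db G\|\le C\|\db g\|$ with $C$ independent of $g$. For large $t$, a $(t,N+1)$-solution on $U'$ therefore yields a $(t,N)$-solution on $U$.

\step{Step 3: We prove that if $U$ is obstructed, $f$ is a holomorphic polynomial, and $\eta>0$, then there is an obstructed set $U'\subset U\times\C$ such that $|e^w-f(p)|<\eta$ for all $(p,w)\in U'$.}

Let $N$ be as in the definition for $U$. Put $\rho=\eta/2$, $f_0=f$, and $f_1=f+\rho$. Choose $a\ge1$ with $|f_0|,|f_1|\le e^a$ on $U$, and $\beta\ge0$ with $4e^a/\rho^2\le e^\beta$. Set
\[
\kappa=a+\beta+4,\qquad L=\beta+4+2N\kappa,\qquad M=\pi+(L+1)\sqrt{L+a}.
\]
Writing $w=x+iy$, define the rectangles
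\begin{align*}
W&=\{-L-1<x<a+1,\ |y|<M+1\},\\
W_0&=\{-L\le x\le a,\ |y|\le M\}.
\end{align*}
Fix a smooth function $\chi$ with compact support in $W$ such that $0\le\chi\le1$ and $\chi=1$ near $W_0$. We claim that at least one of the sets
\[
U'_l=\{(p,w)\in U\times W:|e^w-f_l(p)|<\rho\}\qquad(l=0,1)
\]
is obstructed. That set will serve as $U'$.

Suppose that neither is obstructed. Then for every large integer $\nu$ there is a $(\nu,L+a)$-solution $g^l$ on $U'_l$, for $l=0,1$. Below, $C$ denotes constants independent of $\nu$. Put $\tau=\nu/(L+1)^2$ and
\[
K(w)=e^{\nu w}\sqrt{\tau/\pi}\int_{-\pi}^{\pi}e^{\tau(w-is)^2}\,ds .
\]
This function is entire. Since $\int_\R e^{\tau(w-is)^2}ds=\sqrt{\pi/\tau}$ for every $w$, we have
\begin{equation}\label{sum}
\sum_{j\in\Z}K(w+2\pi ij)=e^{\nu w}.
\end{equation}
For $-L-1\le x\le a$ we have $\tau x^2\le\nu$, and so
\[
|K(w)|\le C\sqrt\nu\,\exp\bigl(\nu x+\nu-\tau\max(|y|-\pi,0)^2\bigr).
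\]
As $\tau(M-\pi)^2=(L+a)\nu$, the following estimates hold in this strip when $\nu$ is large.
\begin{enumerate}
\item[(a)] $|K|\le C\sqrt\nu\,e^{(a+1)\nu}$.
\item[(b)] $|K|\le C\sqrt\nu\,e^{-(L-1)\nu}$ off $W_0$.
\item[(c)] The sum of $|K|$ over those points of a coset $w+2\pi i\Z$ that have $|y|>M$ is at most $C\sqrt\nu\,e^{-(L-1)\nu}$.
\end{enumerate}

Define on $U$
\[
G^l(p)=\sum_{e^w=f_l(p)}\chi(w)K(w)\,g^l(p,w),
\]
the sum being over $w\in W$. There are at most $M+2$ terms, all with $x\le a$, and there are none when $|f_l(p)|\le e^{-L-1}$. So $G^l$ is smooth. The local branches $w=w(p)$ of $\log f_l$ that occur are holomorphic, and their first derivatives are bounded independently of $\nu$. When $\db$ is applied to a term, it falls either on $\chi(w(p))$, in which case (b) applies, or on $g^l(p,w(p))$, in which case it produces only components of $\db g^l$. Hence
\begin{align*}
\|G^l\|&\le C\sqrt\nu\,e^{(a+1)\nu}e^\nu,\\
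\|\db G^l\|&\le C\sqrt\nu\,\bigl(e^{-(L-1)\nu}e^\nu+e^{(a+1)\nu}e^{-(L+a)\nu}\bigr).
\end{align*}

Next, $z\cdot G^l=\sum\chi(w)K(w)$. Where $|f_l|\ge e^{-L}$, this differs from $f_l^\nu$ by at most $C\sqrt\nu\,e^{-(L-1)\nu}$, by \eqref{sum} and (c). Where $|f_l|<e^{-L}$, the same bound holds by (b), because $|f_l^\nu|\le e^{-L\nu}$ there. For large $\nu$ we therefore have
\[
\|G^l\|\le e^{(a+3)\nu},\quad
\|\db G^l\|\le e^{-(L-3)\nu},\quad
\|z\cdot G^l-f_l^\nu\|\le e^{-(L-3)\nu}.
\]

Expanding $1=\rho^{-2\nu}(f_1-f_0)^{2\nu}$ by the binomial theorem gives holomorphic polynomials $P_0,P_1$ such that $P_0f_0^\nu+P_1f_1^\nu=1$ and $|P_l|\le(4e^a/\rho^2)^\nu\le e^{\beta\nu}$ on $U$. Put
\[
G=P_0G^0+P_1G^1,\qquad E=1-z\cdot G,\qquad g=G+Eb .
\]
Then $g$ is a solution on $U$. Both $\|\db G\|$ and $\|E\|$ are at most $2e^{-(L-\beta-3)\nu}$, and $\db E=-z\cdot\db G$. Since $b$ and $\db b$ are bounded, for large $\nu$ we get
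\[
\|g\|\le e^{\kappa\nu},\qquad\|\db g\|\le e^{-(L-\beta-4)\nu}=e^{-2N\kappa\nu}.
\]
Taking $\nu=\lfloor t/\kappa\rfloor$, we obtain a $(t,N)$-solution on $U$ for every large $t$. This contradicts the choice of $N$ and proves the claim.

\step{Step 4: We define the algebra.}

Consider the countably many pairs $(u,\eta)$ and $(f,\eta)$, where $\eta>0$ is rational, $u$ is a polynomial with rational coefficients in finitely many real coordinates of $\C^\omega$, and $f$ is a polynomial with Gaussian rational coefficients in finitely many complex coordinates. List all these pairs, with repetitions allowed, so that the $k$th involves only $z_1,\dots,z_{k+1}$.

Starting from $U_0$, apply Step~2 or Step~3 to each pair in turn. We obtain obstructed sets $U_k\subset\C^{k+2}$ with $U_k\subset U_{k-1}\times\C$. Choose closed discs $\Delta_j$ such that $U_k\subset\Delta_1\times\dots\times\Delta_{k+2}$ for all $k$. The sets
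\[
X_k=\Bigl\{z\in\prod_j\Delta_j:(z_1,\dots,z_{k+2})\in\ol{U_k}\Bigr\}
\]
are nonempty, compact, and decreasing. Let $X=\bigcap_kX_k$ and $A=P(X)$.

\step{Step 5: We prove that $A$ has dense exponentials and is Dirichlet on $X$.}

For each pair $(f,\eta)$ there is a coordinate $w$ with $|e^w-f|\le\eta$ on $X$. Hence $\exp A$ is dense in $A$.

For each pair $(u,\eta)$ there is a coordinate $\zeta$, zero-free on $X$, with $\bigl|\log|\zeta|-u\bigr|\le\eta$ on $X$. Approximating $\zeta$ closely by an exponential $e^h$ with $h\in A$, we get $|\Re h-u|\le2\eta$ on $X$. The polynomials $u$ are dense in $C_\R(X)$ by the Stone--Weierstrass theorem. So $A$ is Dirichlet on $X$.

\step{Step 6: We prove that the maximal ideal space of $A$ is larger than $X$.}

Suppose that $z_1$ and $z_2$ generate the unit ideal of $A$. Then there is a pair $q$ of polynomials with $|z\cdot q-1|<1/2$ on $X$. By compactness the same inequality holds on $X_k$, and hence on $U_k$, for all large $k$. But then $q/(z\cdot q)$ is a bounded holomorphic solution on $U_k$, which is impossible.

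So some multiplicative linear functional on $A$ annihilates both $z_1$ and $z_2$. It is not evaluation at a point of $X$, since $|z_1|^2+|z_2|^2\ge1$ on $X$. By (F3), the Shilov boundary is $X$, and so it is proper. Finally, every exponential is a square, so all Gleason parts are single points by (F4). \qed

\section{Proof of Theorem~\ref{spaces}}\label{spaces-section}

Let $A$ be the algebra of Theorem~\ref{main}.

(i) Identify an arc $J\subset X$ with $[0,1]$, and put $B=\{f\in C(X):f|J\in A\}$. By the Tietze extension theorem, $B\ne C(X)$.

Given disjoint closed sets $E_0,E_1\subset X$, choose $g\in A$ equal to $0$ on $E_0\cap J$ and to $1$ on $E_1\cap J$. Extend $g$ by $0$ on $E_0$ and by $1$ on $E_1$, and then continuously to $X$. This shows that $B$ is normal, and hence natural.

Given $u\in C_\R(X)$ and $\vep>0$, choose $g\in A$ with $|u-\Re g|\le\vep$ on $J$. Extend $u-\Re g$ and $\Im g$ from $J$ to functions $e,s\in C_\R(X)$ with $\|e\|\le\vep$. Then $u-e+is$ lies in $B$, and its real part is within $\vep$ of $u$. So $B$ is Dirichlet on $X$.

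(ii) We use the following consequence of a construction of Feinstein and Izzo \cite{FI1}; see \cite[Theorems~6.1 and~6.2]{Izzo}. Suppose that some nontrivial natural uniform algebra is Dirichlet on $K$, and that every nonempty open subset of the compact metric space $X$ contains a nowhere dense homeomorphic copy of $K$. Then some essential natural uniform algebra is Dirichlet on $X$. With $K=[0,1]$, this covers all manifolds of dimension at least $2$.

A compact $1$-manifold is a finite disjoint union of arcs and circles, and we can take direct sums. For an arc we use $A$, which is essential because it is antisymmetric. For a circle we use $B=\{f\in A:f(0)=f(1)\}$, regarded as an algebra on $[0,1]$ with its endpoints identified. It is antisymmetric. It is also normal, as one sees by adding the identified point, if necessary, to one of two given disjoint closed sets. Hence $B$ is essential and natural.

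It remains to check that $B$ is Dirichlet on the circle. Let $\sigma$ be a real measure on $[0,1)$ that annihilates $B$. Then $\sigma-\lambda(\delta_0-\delta_1)$ annihilates $A$ for some $\lambda\in\C$. By (F3), the point $1$ is a peak point for $A$, so this measure has no mass at $1$. Thus $\lambda=0$. Then $\sigma$ is a real measure annihilating the Dirichlet algebra $A$, and so $\sigma=0$. \qed

\begin{thebibliography}{99}

\bibitem{Alex} H. Alexander, \emph{Polynomial approximation and hulls in sets of finite linear measure in $\C^n$}, Amer. J. Math. \textbf{93} (1971), 65--74.

\bibitem{BT} M. S. Baouendi and F. Treves, \emph{A property of the functions and distributions annihilated by a locally integrable system of complex vector fields}, Ann. of Math. \textbf{113} (1981), 387--421.

\bibitem{BW} A. Browder and J. Wermer, \emph{Some algebras of functions on an arc}, J. Math. Mech. \textbf{12} (1963), 119--130.

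\bibitem{Cole} B. J. Cole, \emph{One-point parts and the peak point conjecture}, Ph.D. dissertation, Yale University, 1968.

\bibitem{DF} H. G. Dales and J. F. Feinstein, \emph{Banach function algebras with dense invertible group}, Proc. Amer. Math. Soc. \textbf{136} (2008), 1295--1304.

\bibitem{Dawson} T. W. Dawson, \emph{Extensions of normed algebras}, Ph.D. thesis, 2003, arXiv:math/0308226.

\bibitem{FI1} J. F. Feinstein and A. J. Izzo, \emph{A general method for constructing essential uniform algebras}, Studia Math. \textbf{246} (2019), 47--61.

\bibitem{FI2} J. F. Feinstein and A. J. Izzo, \emph{A nontrivial uniform algebra regular on the Cantor set}, arXiv:2511.14020.

\bibitem{Gelfand} I. M. Gelfand, \emph{On subrings of the ring of continuous functions}, Uspekhi Mat. Nauk \textbf{12} (1957), 249--251.

\bibitem{Izzo} A. J. Izzo, \emph{A nontrivial uniform algebra Dirichlet on its maximal ideal space}, arXiv:2403.19583.

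\bibitem{IS} A. J. Izzo and E. L. Stout, \emph{Polynomially convex arcs in polynomially convex simple closed curves}, arXiv:2103.17214.

\bibitem{Kerner} H. Kerner, \emph{\"Uberlagerungen und Holomorphieh\"ullen}, Math. Ann. \textbf{144} (1961), 126--134.

\bibitem{Sommese} J. E. Sommese, \emph{On a maximal ideal space separated by a peak point}, Proc. Amer. Math. Soc. \textbf{26} (1970), 471--472.

\bibitem{Stol} G. Stolzenberg, \emph{Uniform approximation on smooth curves}, Acta Math. \textbf{115} (1966), 185--198.

\bibitem{Stout} E. L. Stout, \emph{The Theory of Uniform Algebras}, Bogden \& Quigley, 1971.

\bibitem{W0} J. Wermer, \emph{Dirichlet algebras}, Duke Math. J. \textbf{27} (1960), 373--381.

\bibitem{W1} J. Wermer, \emph{Polynomially convex hulls and analyticity}, Ark. Mat. \textbf{20} (1982), 129--135.

\bibitem{Wilken} D. R. Wilken, \emph{A note on strongly regular function algebras}, Canad. J. Math. \textbf{21} (1969), 912--914.

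\end{thebibliography}

\end{document}
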